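\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thrm]{Definition}

\def\la{\langle}
\def\ra{\rangle}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\Aut{{\rm Aut}}
\def\Sym{{\rm Sym}}
\def\Err{{\rm Err}}
\def\Dic{{\rm Dic}(\Z_4^2)}
\def\ACG{{\rm ACG}}
\def\ACD{{\rm ACD}}
\def\DRR{{\rm DRR}}
\def\Small{{\rm Small}}
\def\NonNor{{\rm NonNor}}
\def\NonNorG{{\rm NonNorG}}

\title{Sharp Asymptotics for Automorphism Groups\\ of Cayley Graphs and Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, among the Cayley graphs of an arbitrary group of order $n$, the
proportion whose automorphism group is not as small as possible is at most
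$(6+o(1))2^{-n/32}$. Both the exponent and the constant are best possible, and the
extremal groups are exactly the groups $Q_8\times Q_8\times\Z_2^k$. The best earlier
bound for general groups decays more slowly than $2^{-\sqrt n}$. We then obtain the
corresponding sharp results for Cayley digraphs, for Cayley graphs of abelian groups,
and for circulant graphs. We also find the optimal exponents for the proportion of
Cayley (di)graphs that are not normal. The proofs do not use the classification of
finite simple groups.
\end{abstract}

\section{Introduction}

A Cayley (di)graph of a group $R$ of order $n$ always admits the left regular
representation $R_L$, and one would like to know how often it has further symmetry.
Babai and Godsil \cite{BG} conjectured that almost every Cayley digraph has
automorphism group $R_L$, that is, is a DRR. Babai, Godsil, Imrich and Lov\'asz
conjectured the same for graphs, provided that $R$ is neither abelian of exponent
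greater than $2$ nor generalized dicyclic (see \cite{BG}). In those two families some
extra automorphisms are unavoidable, and the question is how often there are others.
Bhoumik, Dobson and Morris \cite{BDM} showed that for cyclic groups the proportion of
such exceptional graphs is at most $2(n+\log_2^2n)2^{-n/8}$. Dobson, Spiga and Verret
\cite{DSV} treated all abelian groups, with bounds $2^{-n/24+O(\log^2n)}$ for graphs and
$2^{-n/4+O(\log^2n)}$ for digraphs, and Morris, Spiga and Verret \cite{MSV} treated
generalized dicyclic groups. The digraph conjecture was proved by Morris and Spiga
\cite{MS} in 2021, and the graph conjecture by Xia and Zheng \cite{XZ} in 2023. These
two proofs depend on the classification of finite simple groups. They bound the
exceptional proportion by $2^{-\Omega(n^{0.499}/\log^3n)}$, which to our knowledge is
the best estimate available for general groups.

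In Section 3 we determine the true worst case. For every group $R$, the proportion of
Cayley graphs whose automorphism group is not as small as possible is
$(\kappa(R)+o(1))2^{-n/32}$, where $\kappa(R)$ is an integer between $0$ and $6$ and the
$o(1)$ is exponentially small, uniformly in $R$. Moreover $\kappa(R)=6$ exactly when
$R\cong Q_8\times Q_8\times\Z_2^k$ (Theorem \ref{main}). For digraphs the sharp bound is
$(1+o(1))\binom{n-1}{2}2^{-n/4}$ (Theorem \ref{digraphs}), and for graphs on abelian
groups it is $(3+o(1))2^{-n/16}$ (Theorem \ref{abelian}). For circulant graphs the
proportion is $(1+o(1))2^{-\lfloor n/8\rfloor}$ if $4\mid n$, and at most
$2^{-n/6+o(n)}$ otherwise (Theorem \ref{circulant}).

Section 4 concerns normality. A Cayley (di)graph is \emph{normal} if $R_L$ is normal in
its automorphism group. Xu \cite{Xu} conjectured that almost all are normal, apart from
graphs on $Q_8\times\Z_2^k$, and this was confirmed in \cite{MS,XZ}. We find the optimal
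exponents, which are $n/3$ for digraphs and $n/32$ for graphs (Theorems \ref{nonnordi}
and \ref{nonnor}). This settles further cases of a conjecture of Dobson \cite{Dobson}
that was studied in \cite{BDM} (Corollary \ref{dobson}).

The next section contains the tools. The principal one says that the permutation groups
containing $R_L$ give rise to only $2^{O(\sqrt n\log^2n)}$ partitions into suborbits
(Lemma \ref{count}). Counting partitions instead of groups is also the strategy in Su and
Xia's recent proof \cite{SX} that almost all vertex-transitive (di)graphs are Cayley.
They use the classification to handle minimally transitive groups, whereas a group
properly containing $R_L$ is never minimally transitive. Our other tool is a sharp form
of a theorem of Spiga \cite{Spiga2}. He showed that, outside the two families above, a
fixed group $G>R_L$ acts on a proportion at most $2^{-n/96}$ of the Cayley graphs of $R$.
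We follow his reduction to suborbits of length at most two, replace $96$ by $32$, and
count the cases of equality.

\section{Preliminaries and tools}

We first fix notation and recall three known results, with short proofs in the forms we
need. The counting lemmas come after these. Throughout, $R$ is a group of order $n\ge4$,
and $E$ denotes an arbitrary elementary abelian $2$-group, possibly trivial. We write
$\Err(d)$ for any quantity of absolute value at most $2^{-d+C\sqrt n\log_2^2n}$, where
$C$ is an absolute constant.

\begin{defin}
For $S\subseteq R\setminus\{1\}$, the \emph{Cayley digraph} $\Gamma(R,S)$ has vertex set
$R$ and an arc $(u,v)$ whenever $u^{-1}v\in S$. It is a \emph{Cayley graph} if
$S=S^{-1}$. Let $M(R)$ be the intersection of the automorphism groups of all Cayley
graphs of $R$. A Cayley graph has automorphism group \emph{as small as possible} if that
group is $M(R)$.
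\end{defin}

Lemma \ref{minimal} will show that this agrees with the usual meaning. As in \cite{BDM},
(di)graphs are counted by their connection sets $S$.

\begin{defin}
An \emph{overgroup} is a group $G$ with $R_L\le G\le\Sym(R)$. Its \emph{suborbits} are the
orbits of the stabilizer $G_1$, and they form a partition $\cO(G)$ of $R$.
\end{defin}

For $g\in G$ and $u\in R$, the permutation $g'=(g(u)^{-1})_L\,g\,u_L$ lies in $G_1$, and
\begin{equation}\label{basic}
g(u)^{-1}g(v)=g'(u^{-1}v)\qquad\text{for all }v\in R.
\end{equation}
Each element of $G$ factors uniquely in $R_LG_1$. So if $u$ is fixed and $g$ is uniformly
distributed in $G$, then $g'$ is uniformly distributed in $G_1$. By \eqref{basic},
$G\le\Aut(\Gamma(R,S))$ if and only if $S$ is a union of suborbits. Taking $v=1$ and
$g\in G_1$ shows that the inverse of a suborbit is a suborbit. A point $h$ is fixed by
$G_1$ if and only if $h_L$ normalizes $G_1$. Hence the fixed points of $G_1$ form a
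subgroup $H=H(G)$ of $R$, left multiplication by $H$ permutes the suborbits, and $G$ has
$|R:H|$ distinct point stabilizers.

\begin{defin}
Let $\cP(G)=\{O\cup O^{-1}:O\in\cO(G)\}$. The \emph{defect} and the \emph{directed defect}
of $G$ are
$$\delta(G)=|\cP(R_L)|-|\cP(G)|\qquad\text{and}\qquad\vec\delta(G)=n-|\cO(G)|.$$
Let $B=B(G)$ be the set of those $x\in R$ whose cell in $\cP(G)$ is larger than
$\{x,x^{-1}\}$, and let $B_2$ be the set of involutions in $B$.
\end{defin}

The proportion of Cayley graphs of $R$ that admit $G$ is exactly $2^{-\delta(G)}$, and for
digraphs it is $2^{-\vec\delta(G)}$. In particular, $\delta(G)=0$ if and only if
$G\le M(R)$. The set $B$ consists of $(|B|+|B_2|)/2$ cells of $\cP(R_L)$, and these are
merged at least two at a time in $\cP(G)$. Therefore
\begin{equation}\label{defect}
\delta(G)\ge\frac{|B|+|B_2|}{4},\quad\text{with equality if all suborbits have length at most }2.
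\end{equation}

Our examples come from a version of the generalized wreath construction used in \cite{BDM}.

\begin{defin}
Let $H<R$ contain an involution $z$ that is central in $R$. Let $W(H,z)$ be generated by
$R_L$ and the permutations that multiply one left coset of $H$ by $z$ and fix all other
points.
\end{defin}

These permutations generate a normal subgroup of $W(H,z)$ containing $z_L$. So the
suborbits are $\{h\}$ for $h\in H$ and $\{x,xz\}$ for $x\notin H$, and
$$B(W(H,z))=\{x\notin H:x^2\ne z\}.$$
If $|R:H|\ge3$ then $R_L$ is not normal in $W(H,z)$, since some nonidentity element of the
stabilizer of $1$ fixes more than half of $R$ and so is not a group automorphism.

The first known result is \cite[Theorem 1.1]{Spiga2}. The opening of the proof is Spiga's.

\begin{lem}[Spiga]\label{sixth}
If a transitive group of degree $n$ has a suborbit of length greater than $2$, then at least
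$n/6$ points lie in such suborbits.
\end{lem}

\begin{proof}
Call two point stabilizers \emph{far} if their intersection has index greater than $2$ in
each. Suppose there are $m$ distinct stabilizers. Each is the stabilizer of $n/m$ points and
is far from the same number $b\ge1$ of others. Assume for a contradiction that $m>6b$.

Let $X,Y$ be far, let $D=X\cap Y$, and let $\cW$ be the set of stabilizers far from neither,
so that $|\cW|\ge m-2b$. For $W\in\cW$, the subgroups $W\cap X$ and $W\cap Y$ are distinct and
have index $2$ in $W$. Thus $W=(W\cap X)(W\cap Y)$ and $|W:W\cap D|=4$. As $|X:D|>2$, this
gives $D\le W$ and $|X:D|=4$. So $W$ is determined by the pair $(W\cap X,W\cap Y)$, and each
coordinate has at most three possible values.

Suppose $W,W'\in\cW$ differ in both coordinates, so that $W\cap W'\cap X=W\cap W'\cap Y=D$.
Write an element of $W\cap W'$ as $xy=x'y'$ according to the two factorizations. Then
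$x'^{-1}x=y'y^{-1}\in D$, so $x,y\in W'$ and hence $x,y\in D$. Thus $W$ and $W'$ are far.
Each $W$ shares a coordinate with at most four others, so $m-2b\le|\cW|\le5+b$. This forces
$b=1$. Then $m$ is even, so $m=8$ and $|\cW|=6$. Now every member of $\cW$ has its whole row
and column of the $3\times3$ grid in $\cW$, which gives $|\cW|=9$, a contradiction.
\end{proof}

The second is a case of a theorem of Bergman and Lenstra \cite{BL}.

\begin{lem}\label{types}
Let $G\ne R_L$ be an overgroup whose suborbits have length at most $2$. Let $H=H(G)$, and let
$\sigma$ be the permutation of $R$ whose cycles are the suborbits. Then at least one of the
following holds, and both hold if $|R:H|=2$.
\begin{enumerate}
\item[\rm(I)] $|G_1|=2$ and $\sigma\in\Aut(R)$.
\item[\rm(II)] There is an involution $z\in H\cap Z(R)$ with $\sigma(x)=xz$ for all $x\notin H$.
\end{enumerate}
Furthermore, let $I=\{x\notin H:\sigma(x)=x^{-1}\}$, so that $R$ is the disjoint union of $H$,
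$I$ and $B$. Then for $x\in I$ and $h\in H$,
\begin{equation}\label{coset}
hx\in I\iff xhx^{-1}=h^{-1}.
\end{equation}
\end{lem}

\begin{proof}
We have $\sigma(hx)=h\sigma(x)$ for $h\in H$, which gives \eqref{coset}. If $|G_1|=2$, then
$R_L$ is normal in $G$ and (I) holds. If $|R:H|=2$, then there are only two point stabilizers.
They meet trivially, so $|G_1|=2$. In this case $x^{-1}\sigma(x)$ is constant on the coset
$R\setminus H$.

Suppose $|G_1|>2$. For $w\notin H$ write $\{1,z_w\}$ for the $G_w$-orbit of $1$. Let
$v,w\notin H$ satisfy $G_1\cap G_v\ne G_1\cap G_w$. Then $G_1\cap G_v\cap G_w$ has order
$|G_1|/4$, while $G_v\cap G_w$ has order at least $|G_1|/2$. So $G_v\cap G_w$ moves $1$, and
$z_v=z_w$. The groups $G_1\cap G_w$ with $w\notin H$ are nontrivial and have trivial
intersection, so they are not all equal. Hence $z_w$ does not depend on $w$. Translating by
$x=w^{-1}$, we see again that $x^{-1}\sigma(x)$ is constant on $R\setminus H$.

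In either situation call this constant $z$. It is an involution because $\sigma$ is. It lies
in $H$, since otherwise $\sigma(z)=1$. Finally, $\sigma(x^{-1})=\sigma(x)^{-1}$ shows that $z$
commutes with every element of $R\setminus H$, and these generate $R$.
\end{proof}

The third collects classical facts about inverted elements; see Liebeck and MacHale \cite{LM}
for much more.

\begin{lem}\label{invert}
Let $H$ be a finite group and $\alpha\in\Aut(H)$.
\begin{enumerate}
\item[\rm(1)] If $\alpha$ inverts more than $3/4$ of $H$, then it inverts all of $H$, and $H$ is
abelian.
\item[\rm(2)] If $H$ is nonabelian and $\alpha$ inverts more than $2/3$ of $H$, then it inverts
exactly $3/4$ of $H$. Moreover $H'=\la c\ra$ has order $2$, and $\alpha(h)=h^{-1}c$ for the
remaining $h$.
\item[\rm(3)] If $z$ is a central involution and $H/\la z\ra$ is abelian, then at most $3/4$ of
the elements of $H$ have square $z$.
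\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be the set of inverted elements. If $H$ is abelian then $J$ is a subgroup. So for (1)
and (2) assume that $H$ is nonabelian and $|J|>2|H|/3$. If $u,w,uw\in J$, then $u$ and $w$
commute. Hence $|C_H(u)|\ge2|J|-|H|>|H|/3$ for $u\in J$. As $J$ generates $H$, it contains
noncommuting elements $u,v$, and their centralizers have index $2$. The set
$J\setminus C_H(u)$ is disjoint from its left translate by $u$, so it has at most $|H|/4$
elements. Thus $|J|\le3|H|/4$, proving (1).

It also follows that $\alpha$ inverts more than $5/6$ of the $\alpha$-invariant group $C_H(u)$.
By (1), this group is abelian and lies in $J$, and so does $C_H(v)$. Therefore
$J=C_H(u)\cup C_H(v)$, $Z(H)=C_H(u)\cap C_H(v)$ and $H\setminus J=uvZ(H)$. Now (2) follows with
$c=[u,v]$.

If (3) fails and $x^2=z$, then more than half of the elements $y$ satisfy $y^2=(xy)^2=z$. None of
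them commutes with $x$. But $|H'|\le2$ gives $|H:C_H(x)|\le2$.
\end{proof}

We come to the main counting lemma. Two sets of about $\sqrt n$ elements can have a product set
covering a group of order $n$ (compare \cite{KL}), and the orbits of a permutation group can be
found from $O(\log n)$ random elements (compare \cite{BCFLS}). Together these ideas give a short
description of $\cO(G)$.

\begin{lem}\label{count}
As $G$ ranges over all overgroups, there are at most
$n^{4\lceil\sqrt n\rceil\lceil8\ln n\rceil}=2^{O(\sqrt n\log^2n)}$ distinct partitions $\cO(G)$.
\end{lem}

\begin{proof}
Put $m=\lceil\sqrt n\rceil$ and $t=\lceil8\ln n\rceil$. A \emph{sample} is a tuple
$(a_i,b_i,a_i',b_i')_{i\le m}\in R^{4m}$. It \emph{links} $a_i^{-1}b_j$ to $(a_i')^{-1}b_j'$ for
all $i,j\le m$. A list of samples determines a partition of $R$, namely the connected components
of the graph of links. There are $n^{4mt}$ lists of $t$ samples, so it is enough to show that
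every $\cO(G)$ arises from one of them.

Fix $G$. Form a random sample by choosing all $a_i,b_i\in R$ and one $g\in G$ uniformly and
independently, and setting $a_i'=g(a_i)$ and $b_i'=g(b_i)$. By \eqref{basic}, every link stays
within a suborbit. Fix $x\in R$, and let $Y$ count the pairs $(i,j)$ with $a_i^{-1}b_j=x$. These
$m^2$ events are pairwise independent and each has probability $1/n$. With $\mu=m^2/n\ge1$, the
Cauchy--Schwarz inequality gives
$$\Pr(Y>0)\ge\frac{({\mathbb E}Y)^2}{{\mathbb E}Y^2}\ge\frac{\mu^2}{\mu+\mu^2}\ge\frac12.$$
Condition on values of the $a_i$ and $b_j$ with $Y>0$, and pick a pair with $a_i^{-1}b_j=x$. As
$g$ is still uniform, \eqref{basic} shows that this pair links $x$ to a uniformly distributed
element of its suborbit.

Now draw independent samples one after another. Let $\cQ$ be the partition determined by those
drawn so far, starting from the partition into singletons. It refines $\cO(G)$; put
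$\Delta=|\cQ|-|\cO(G)|$. In each suborbit at most one cell of $\cQ$ occupies more than half of the
suborbit. So at least $\Delta$ cells occupy at most half of theirs. The next sample links each of
these to a different cell with probability at least $1/4$. If $k$ cells are linked to other cells,
then the number of cells falls by at least $k/2$. Hence the expected next value of $\Delta$ is at
most $7\Delta/8$. After $t$ samples, ${\mathbb E}\Delta\le(n-1)e^{-t/8}<1$. So some list has
$\Delta=0$, that is, $\cQ=\cO(G)$.
\end{proof}

\begin{cor}\label{sieve}
The following hold for Cayley graphs of $R$, and also for Cayley digraphs with $\vec\delta$ and
$\cO$ in place of $\delta$ and $\cP$.
\begin{enumerate}
\item[\rm(1)] The proportion of $\Gamma$ with $\delta(\Aut(\Gamma))\ge d$ is $\Err(d)$.
\item[\rm(2)] Let $0<d<d'$. Suppose that every overgroup has defect $0$, $d$, or at least $d'$, and
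that those of defect $d$ give exactly $k$ partitions $\cP(G)$. Then the proportion of $\Gamma$ with
$\delta(\Aut(\Gamma))>0$ is $k2^{-d}+\Err(d')$.
\end{enumerate}
\end{cor}

\begin{proof}
Whether $\Gamma$ admits $G$ depends only on $\cP(G)$, which is determined by $\cO(G)$. So (1) and the
upper bound in (2) follow from Lemma \ref{count} by summing over partitions. If $G$ and $G^*$ give
different partitions of defect $d$, then $\la G,G^*\ra$ has defect greater than $d$, and so at least
$d'$. Inclusion--exclusion gives the lower bound $k2^{-d}-\binom k22^{-d'}$, and Lemma \ref{count}
bounds $k$.
\end{proof}

It remains to understand overgroups of small defect. Defect $0$ leads to the familiar exceptional
families (see \cite{Watkins,MSV}). Recall that a nonabelian group is \emph{generalized dicyclic} if it
has an abelian subgroup of index $2$ that is inverted, under conjugation, by an element of order $4$
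outside it.

\begin{lem}\label{minimal}
If $M(R)\ne R_L$, then $R$ is abelian of exponent greater than $2$ or generalized dicyclic. In that
case $|M(R):R_L|=2$ unless $R\cong Q_8\times E$.
\end{lem}

\begin{proof}
Apply Lemma \ref{types} to $G=M(R)$, for which $B=\emptyset$. By \eqref{coset}, every $x\notin H$
inverts $H$, so $H$ is abelian. If $|R:H|=2$, then $|G_1|=2$ and $x^2=z$ for $x\notin H$. So $R$ is
generalized dicyclic or is $\Z_4\times E$. Otherwise there are $x,y$ with $x,y,xy\notin H$, so $H$ has
exponent at most $2$ and is central. In type (I), $\sigma$ is then inversion, and $R$ is abelian of
exponent greater than $2$. In type (II), $R/\la z\ra$ has exponent $2$, and Lemma \ref{invert}(3) gives
$|R:H|=4$. Hence $R=\la x,y\ra H\cong Q_8\times E$.
\end{proof}

One group of order $32$ will need a name:
$$\Dic=\la a,y,x\mid a^4=y^4=[a,y]=1,\ x^2=y^2,\ xax^{-1}=a^{-1},\ xyx^{-1}=y^{-1}\ra.$$
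For a group automorphism whose fixed subgroup has index $2$, the bound $n/32$ below and the use of
\eqref{coset} appear in \cite[Lemma 2.5]{Spiga1}.

\begin{lem}\label{gap}
Let $G$ be an overgroup with $0<\delta(G)<n/24$. Then $\delta(G)=n/32$, all suborbits have length at
most $2$, and $|B|=n/8$. In the notation of Lemma \ref{types}, one of the following holds.
\begin{enumerate}
\item[\rm(a)] $|R:H|=2$, and $H'=\la c\ra$ has order $2$ with $c\ne z$. The elements of $I$ have square
$z$, and those of $B$ have square $zc$.
\item[\rm(b)] $G$ has type {\rm(I)}, $|R:Z(R)|=4$ and $|R'|=2$. There is a subgroup $C\ge Z(R)$ of index
$2$ such that $\sigma$ inverts every element of $R\setminus C$.
\item[\rm(c)] $G$ has type {\rm(II)}, and $R$ can be identified with $\Dic\times E$ so that
$H=\la a,y^2\ra\times E$ and $z=y^2$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{defect}, $0<|B|<n/6$. Every suborbit of length greater than $2$ lies in $B$, so by Lemma
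\ref{sixth} there is none, and Lemma \ref{types} applies. Put $m=|R:H|$. If $x\in I$ and more than half
of $Hx$ lies in $I$, then by \eqref{coset} conjugation by $x$ inverts a generating set of $H$. It
therefore induces an automorphism of $H$.

\smallskip
\noindent\emph{Case 1: $H$ is nonabelian.} By Lemma \ref{invert}(1), at least a quarter of each coset
$Hx\ne H$ lies in $B$. So $(m-1)/(4m)<1/6$, and $m=2$. Thus (II) holds, the elements of $I$ have square
$z$, and $I$ contains more than $2/3$ of $R\setminus H$. Fix $x\in I$. Lemma \ref{invert}(2) shows that
$|B|=n/8$, that $H'=\la c\ra$ has order $2$, and that $(hx)^2=h(xhx^{-1})x^2=cz$ for $hx\in B$. If $c=z$,
then \eqref{defect} gives $\delta(G)=n/16$. So $c\ne z$, $\delta(G)=n/32$, and (a) holds.

\smallskip
From now on $H$ is abelian. A coset $Hx\ne H$ then either lies in $I$, in which case we call it
\emph{good}, or has at least half of its elements in $B$. The number $b$ of cosets of the second sort
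satisfies $1\le b<m/3$.

\smallskip
\noindent\emph{Case 2: $H$ has exponent at most $2$.} In type (I), $\sigma$ inverts every element of
$H\cup I$, so $B=\emptyset$ by Lemma \ref{invert}(1). This is a contradiction. In type (II), every element
outside $B$ has square in $\la z\ra$. Lemma \ref{invert}(1), applied to the identity automorphism, shows
that $R/\la z\ra$ is elementary abelian. Hence $B=B_2$, and $|B|<n/12$ by \eqref{defect}. As
$|H|\le2|B|$, we get $|I|>3n/4$, contrary to Lemma \ref{invert}(3).

\smallskip
\noindent\emph{Case 3: $H$ has exponent greater than $2$.} By \eqref{coset}, all elements of good cosets
invert $H$. They therefore lie in a single nontrivial coset of $C=C_R(H)$, so $m-1-b\le m/2$. Together with
$1\le b<m/3$, this forces $m=4$ and $b=1$. Thus $|R:C|=2$ and $R\setminus C\subseteq I$. The group $C$ is
abelian, as $H$ is a central subgroup of index $2$ in it.

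Since $|B|<n/4$, there is some $y\in I\cap C$. Let $\Omega=\{h\in H:h^2=1\}$, which is central in $R$. By
\eqref{coset}, $I\cap C=\Omega y$ and $B=(H\setminus\Omega)y$. Now $|B|<n/6$ gives $|H:\Omega|=2$. So
$|B|=n/8$ and $B=ay\Omega$, where $a\in H$ has order $4$. As $y\ne y^{-1}\in I\cap C$, the element $y^2$ is
an involution in $\Omega$. All elements of $B$ have square $a^2y^2$. As in Case 1, it follows that
$a^2\ne y^2$ and $\delta(G)=n/32$. Hence $C=\la a\ra\times\la y\ra\times E$ and $H=\la a,y^2\ra\times E$.

Let $x\notin C$. In type (I), the automorphism $\sigma$ inverts $x$, $y$ and $xy$, so $x$ commutes with $y$.
Then $Z(R)=\la y,\Omega\ra$ and $R'=\la a^2\ra$, giving (b). In type (II), $y$ and all elements of $Cx$ have
square $z$. So $x^2=y^2$ and $x$ inverts $C$, giving (c).
\end{proof}

\begin{defin}
Let $\kappa(R)$ be the number of distinct partitions $\cP(G)$ with $\delta(G)=n/32$.
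\end{defin}

\begin{lem}\label{six}
We have $\kappa(R)\le6$, with equality if and only if $R\cong Q_8\times Q_8\times E$.
\end{lem}

\begin{proof}
In case (c) of Lemma \ref{gap}, the subgroup $H\la x\ra$ has index $2$ and misses $B$, so
$\cP(G)=\cP(W(H\la x\ra,z))$. Thus every partition to be counted arises from (a) or (b). In (a), the
subgroup $H$ determines $z$ and $c$, and hence the partition.

Suppose that (b) occurs. There are at most three choices of $C$, and $C$ determines the automorphism
$\sigma$. If (a) also occurs, then $\la c\ra=R'$. In the abelian group $R/R'$, all elements outside $H/R'$
then have the same nontrivial square. So $H/R'$ is the set of elements of order at most $2$, and $H$ is
unique. Hence $\kappa(R)\le4$.

Now let $H_1,\dots,H_k$ be the distinct subgroups occurring in (a), with associated elements $z_i,c_i$, and
assume $k\ge6$. We show that $k=6$ and $R\cong Q_8\times Q_8\times E$. Each $Z_i=\la z_i,c_i\ra$ is a central
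Klein four-group generated by squares. Let $i\ne j$ and $K=H_i\cap H_j$. Modulo $Z_iZ_j$, every element
outside $K$ has trivial square and therefore inverts $K$. Choosing $u,v$ with $u,v,uv\notin K$, we see that
the elements of $K$ also have trivial square modulo $Z_iZ_j$. So the subgroup $Z$ generated by all squares in
$R$ equals $Z_iZ_j$, whenever $i\ne j$.

The $n/4$ elements outside $H_i\cup H_j$ have their squares in $Z_i\cap Z_j$. At most $n/8$ of them have
square different from $z_i$, and likewise for $z_j$. So $z_i,z_j\in Z_i\cap Z_j$. If $|Z|>4$, then the $Z_i$
are distinct, all $z_i$ are equal, and $|Z|=8$. This allows only three subgroups $Z_i$. Hence $|Z|=4$.

Regard $V=R/Z$ as a vector space over $\F_2$. For each of the three involutions $c\in Z$, squaring induces a
quadratic form $q_c:V\to Z/\la c\ra\cong\F_2$, and these three forms have sum $0$. Let $\ell_i$ be the linear
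form with kernel $H_i/Z$. Then $q_{c_i}=1$ wherever $\ell_i=1$.

Suppose $c_i=c_j=c$ with $i\ne j$, and put $V_c=\ker\ell_i\cap\ker\ell_j$. Then $q_c=1$ outside $V_c$. Let
$u,v$ span a complement to $V_c$, and let $0\ne w\in V_c$. A quadratic form sums to $0$ over the
three-dimensional space $\la u,v,w\ra$, so $q_c(w)=0$. Thus $V_c$ is exactly the zero set of $q_c$. Every
$\ell_h$ with $c_h=c$ must vanish on $V_c$, so $c$ occurs at most three times among $c_1,\dots,c_k$.

As $k\ge6$, two involutions $c,c'$ each occur at least twice. The third form $q_c+q_{c'}$ equals $1$ only on
the symmetric difference of $V_c$ and $V_{c'}$, which is less than half of $V$. So the third involution does
not occur, and $k=6$. The six forms $\ell_i$ are distinct, so no nonzero linear form vanishes on both $V_c$
and $V_{c'}$. In suitable coordinates, therefore,
$$q_c=x_1+x_2+x_1x_2\qquad\text{and}\qquad q_{c'}=x_3+x_4+x_3x_4.$$
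These forms determine all squares and commutators in $R$, and hence a presentation of $R$. They are the forms
of $Q_8\times Q_8\times E$.

Conversely, let $R=Q_8\times Q_8\times E$ and $z=(-1,-1,1)$. Choose one of the two factors $Q_8$ and a subgroup
of order $4$ in it, and let $H$ be the preimage of that subgroup under the projection. Then $B(W(H,z))$
consists of the elements outside $H$ whose other quaternion coordinate is $\pm1$. It has $n/8$ elements and no
involutions, so the defect is $n/32$. The six choices give different sets $B$, so $\kappa(R)=6$.
\end{proof}

\section{Normal Cayley (Di)graphs}

Here we count the (di)graphs whose automorphism group is as small as possible. By Lemma \ref{minimal} they are
normal, except for graphs on $Q_8\times E$. Adapting the notation of \cite{BDM}, let $\ACG(R)$ and $\ACD(R)$ be
the sets of all Cayley graphs and all Cayley digraphs of $R$. Let $\Small(R)$ be the set of Cayley graphs with
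automorphism group $M(R)$, and $\DRR(R)$ the set of Cayley digraphs with automorphism group $R_L$.

\begin{thrm}\label{main}
For every group $R$ of order $n$,
$$\frac{|\ACG(R)\setminus\Small(R)|}{|\ACG(R)|}=\kappa(R)\,2^{-n/32}+\Err(n/24).$$
Here $\kappa(R)\le6$, with equality if and only if $R\cong Q_8\times Q_8\times E$. In particular, the proportion
is at most $(6+o(1))2^{-n/32}$ uniformly in $R$, and this is best possible.
\end{thrm}

\begin{proof}
A Cayley graph $\Gamma$ lies outside $\Small(R)$ exactly when $\delta(\Aut(\Gamma))>0$. By Lemma \ref{gap}, we may
apply Corollary \ref{sieve}(2) with $d=n/32$ and $d'=n/24$. Lemma \ref{six} gives the assertions about
$\kappa(R)$.
\end{proof}

Defects are integers, so $\kappa(R)=0$ unless $32\mid n$. Conversely, every multiple of $32$ is the order of a group
with $\kappa(R)>0$. To see this, take
$$R=A\times\la w,x\mid w^{2k}=1,\ x^2=w^k,\ xwx^{-1}=w^{-1}\ra\quad\text{and}\quad G=W(A\times\la w\ra,x^2).$$
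If $A$ is dihedral of order $8$, then $n=32k$ and \eqref{defect} gives $\delta(G)=n/32$. If $A=S_3$ and $k$ is odd,
then $\delta(G)=n/24$ and $\kappa(R)=0$. So the constant $24$ in the error term is also best possible.

The same tools give the exponent for each individual group, and they apply to sparser graphs as well. We do not claim
that the range of $p$ below is optimal.

\begin{cor}
Let $\delta_R$ be the least positive defect of an overgroup. Then
$$\log_2\frac{|\ACG(R)\setminus\Small(R)|}{|\ACG(R)|}=-\delta_R+O(\sqrt n\log^2n)=-(1+o(1))\delta_R.$$
Moreover, suppose that each set $\{x,x^{-1}\}$ with $x\ne1$ is put into $S$ independently with probability $p\le1/2$,
where $p\sqrt n/\log^2n\to\infty$. Then $\Gamma(R,S)\in\Small(R)$ with probability at least $1-e^{-(1-o(1))pn/32}$.
\end{cor}

\begin{proof}
The proportion is at least $2^{-\delta_R}$, it is $\Err(\delta_R)$ by Corollary \ref{sieve}(1), and
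$\delta_R\ge n/32$. For the second part, $p^k+(1-p)^k\le(1-p)^{k-1}$ for $k\ge1$. So $S$ is a union of cells of
$\cP(G)$ with probability at most $(1-p)^{\delta(G)}$. Now sum over partitions, using Lemmas \ref{count} and
\ref{gap}.
\end{proof}

For digraphs the analysis of defects is much easier. The inequality $\vec\delta(G)\ge n/4$ in the next proof is well
known; see \cite[Lemma 3.1]{MS}.

\begin{thrm}\label{digraphs}
Let $\nu(R)$ be the number of pairs $(H,z)$ in which $H$ is a subgroup of index $2$ in $R$ and $z$ is an involution in
$H\cap Z(R)$. Then
$$\frac{|\ACD(R)\setminus\DRR(R)|}{|\ACD(R)|}=\nu(R)\,2^{-n/4}+\Err(n/3).$$
Here $\nu(R)\le\binom{n-1}2$, with equality if and only if $R$ is an elementary abelian $2$-group.
\end{thrm}

\begin{proof}
Let $G\ne R_L$ be an overgroup and $H=H(G)$. If $|R:H|\ge3$, then $\vec\delta(G)\ge(n-|H|)/2\ge n/3$. If $|R:H|=2$, then
$H$ permutes the suborbits outside $H$ transitively. They have a common length $k\ge2$, and
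$\vec\delta(G)=(1-1/k)n/2$. This is at least $n/3$ unless $k=2$. In that case $\vec\delta(G)=n/4$, and Lemma \ref{types}
gives $|G_1|=2$ and $\cO(G)=\cO(W(H,z))$ for one of the pairs $(H,z)$. Distinct pairs give distinct partitions, so
Corollary \ref{sieve}(2) yields the formula.

There are at most $n-1$ subgroups of index $2$, and each contains at most $n/2-1$ involutions. Equality holds in both
counts exactly when $R$ is an elementary abelian $2$-group.
\end{proof}

We now specialize to abelian groups, written additively. The map $\iota(x)=-x$ preserves every Cayley graph, so adjoining
it to $G$ does not change $\cP(G)$. In the next two proofs we therefore assume $\iota\in G$, so that $\cP(G)=\cO(G)$. Put
$T=R\setminus B$. By \eqref{basic},
\begin{equation}\label{step}
g(u+x)=g(u)\pm x\qquad\text{for all }g\in G,\ u\in R,\ x\in T.
\end{equation}

\begin{thrm}\label{abelian}
If $R$ is abelian, then
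$$\frac{|\ACG(R)\setminus\Small(R)|}{|\ACG(R)|}=
\begin{cases}3\cdot2^{-n/16}+\Err(n/12)&\text{if }R\cong\Z_4^2\times E,\\ \Err(n/12)&\text{otherwise.}\end{cases}$$
\end{thrm}

\begin{proof}
Suppose $0<\delta(G)<n/12$, so that $|B|+|B_2|<n/3$. Let $\Omega=\{x:2x=0\}$ and $t=|R:\Omega|$. Take $b\in B$, and
$b'\ne\pm b$ in its suborbit. If $x$ and $b-x$ both lie in $T$, then \eqref{step} gives
\begin{equation}\label{half}
b'=\pm(2x-b).
\end{equation}
There are at least $n-2|B|$ such $x$, while \eqref{half} has at most $2n/t$ solutions. Hence $|B|\ge n/2-n/t$.

The fixed subgroup of $G_0$ is $H=T\cap\Omega$, and by \eqref{step} the set $B$ is a union of cosets of $H$. If
$H\ne\Omega$, then $|B|\ge|B_2|\ge n/(2t)$. This gives $|B|+|B_2|\ge\max\{n/t,\,n/2-n/(2t)\}\ge n/3$, a contradiction. So
$B$ is a union of $j$ cosets of $\Omega$, where $\max\{1,t/2-1\}\le j<t/3$. The only solution is $t=4$, $j=1$.

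Thus $B=b+\Omega$ and $\delta(G)=n/16$. Since $B=-B$, the set $\Omega\cup B$ is a subgroup of index $2$. Every $x$ outside
it satisfies \eqref{half}, and $b'\in B$ then gives $2x\in\Omega$. So $R/\Omega\cong\Z_2^2$ and $R\cong\Z_4^2\times E$.
Equation \eqref{half} also shows that $B$ determines $\cP(G)$, so there are at most three such partitions. All three occur:
adjoin to $\la R_L,\iota\ra$ the automorphism $(i,j,e)\mapsto(-i,j,e)$ or one of its conjugates in $\Aut(R)$. Corollary
\ref{sieve}(2) completes the proof.
\end{proof}

For cyclic groups we obtain the following sharp form of the theorem of Bhoumik, Dobson and Morris.

\begin{thrm}\label{circulant}
We have
$$\frac{|\ACG(\Z_n)\setminus\Small(\Z_n)|}{|\ACG(\Z_n)|}=
\begin{cases}2^{-\lfloor n/8\rfloor}+\Err(n/6)&\text{if }4\mid n,\\ \Err(n/6)&\text{otherwise.}\end{cases}$$
In both cases, the proportion of circulant graphs of order $n$ that are not normal is $\Err(n/6)$.
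\end{thrm}

\begin{proof}
We may assume that $n$ is large. Let $\delta(G)>0$. If $0\ne x\in T$, then each $g\in G$ preserves $\Gamma(\Z_n,\{\pm x\})$,
whose components are cycles or single edges. So $g$ has the form $u\mapsto\pm u+c$ on each coset of $\la x\ra$, and in
particular $\la x\ra\subseteq T$. Suppose $K,L\subseteq T$ are subgroups with $|K\cap L|\ge3$. The sign of $g\in G_0$ on a
coset $k+L$, with $k\in K$, must then agree with its sign on $K$. Hence $K+L\subseteq T$.

It follows that $T$ is the union of the subgroups $K_1,\dots,K_r$ that are maximal subject to lying in $T$, and that any two
of these share at most two elements. Let $K_1$ be the largest. Then $|K_i|\le\sqrt{2n}$ for $i\ge2$. Also $r=O(\log n)$,
because $4$ and each odd prime divide at most one of the orders $|K_i|$. So $|T|\le|K_1|+O(\sqrt n\log n)$. If $K_1$ has
index at least $3$, then \eqref{defect} gives $\delta(G)\ge n/6-O(\sqrt n\log n)$.

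Otherwise $n$ is even and $K_1$ consists of the even residues. Then $G_0=F\cup\iota F$, where $F$ is the pointwise stabilizer
of $K_1$. Suppose some element of $F$ acts on the odd residues as $u\mapsto-u+c$. Its conjugates under translation by
$k\in K_1$ act there as $u\mapsto-u+c+2k$. So there are at most two suborbits of odd residues, and $\delta(G)\ge n/4-2$.

In the remaining case, $F$ acts on the odd residues as the translations by a nontrivial subgroup $L\le K_1$. The suborbits
there are the sets $\pm u+L$, of which there are at most $n/(4|L|)+1$. So $\delta(G)\ge n/6-1$ unless $|L|=2$. If $|L|=2$,
then $4\mid n$ and $G_0$ consists of the multiplications by $\pm1$ and $\pm(1+n/2)$. Here $B$ is the set of odd residues
other than $\pm n/4$, and $\delta(G)=\lfloor n/8\rfloor$. This group exists whenever $4\mid n$, and it normalizes
$(\Z_n)_L$. Both assertions now follow from Corollary \ref{sieve}, since $\Err$ absorbs the term $O(\sqrt n\log n)$.
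\end{proof}

\section{Non-normal Cayley (Di)graphs}

Let $\NonNor(R)$ and $\NonNorG(R)$ be the sets of non-normal Cayley digraphs and graphs of $R$. We ask whether these obey
better bounds than those of Section 3. For digraphs they do.

\begin{thrm}\label{nonnordi}
For every group $R$ we have $|\NonNor(R)|/|\ACD(R)|=\Err(n/3)$. If $R=\Z_n$ and $6\mid n$, then this proportion is at least
$2^{-n/3}$.
\end{thrm}

\begin{proof}
The proof of Theorem \ref{digraphs} shows that $|G:R_L|\le2$ whenever $\vec\delta(G)<n/3$. So Corollary \ref{sieve}(1) gives
the upper bound. For the lower bound, $W(3\Z_n,n/2)$ has directed defect $n/3$ and does not normalize $R_L$.
\end{proof}

For graphs we must exclude $Q_8\times E$, which has no normal Cayley graphs. Exactly one other family prevents an improvement
of the exponent $n/32$.

\begin{thrm}\label{nonnor}
If $R\not\cong Q_8\times E$, then
$$\frac{|\NonNorG(R)|}{|\ACG(R)|}=
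\begin{cases}2\cdot2^{-n/32}+\Err(n/24)&\text{if }R\cong\Dic\times E,\\ \Err(n/24)&\text{otherwise.}\end{cases}$$
Moreover $\kappa(\Dic\times E)=2$.
\end{thrm}

\begin{proof}
Let $G$ be the automorphism group of a non-normal Cayley graph, so that $|G_1|>2$. By Lemma \ref{minimal}, $\delta(G)>0$. If
$\delta(G)<n/24$, then case (c) of Lemma \ref{gap} holds, since $|G_1|=2$ in cases (a) and (b). Corollary \ref{sieve}(1) now
settles all groups other than $\Dic\times E$.

Let $R=\Dic\times E$ and $\Omega=\la a^2,y^2\ra\times E$. The elements of $\Omega$, $a\Omega$ and $ay\Omega$ have squares $1$,
$a^2$ and $a^2y^2$ respectively, and all other elements have square $y^2$. As $|R'|=4$, case (b) does not occur. So, as in the
proof of Lemma \ref{six}, every partition of defect $n/32$ arises from case (a). There $z$ has at least $3n/8$ square roots, so
$z=y^2$ and $B$ is $a\Omega$ or $ay\Omega$. Since $z$ and $B$ determine the partition, $\kappa(R)\le2$. The two possibilities
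are realized by $W(\la ay,\Omega\ra,y^2)$ and $W(\la a,\Omega\ra,y^2)$.

Theorem \ref{main} now gives the upper bound. Neither of these two overgroups normalizes $R_L$, and the group they generate has
defect at least $n/24$ by Lemma \ref{gap}. Hence the proportion is at least $2\cdot2^{-n/32}-2^{-n/24}$.
\end{proof}

Dobson \cite{Dobson} conjectured that normality remains typical among the Cayley (di)graphs whose automorphism group is larger
than the minimum. For circulants, \cite{BDM} proves this for many odd orders, and gives counterexamples of odd and of twice odd
order. Our estimates decide it for all circulants of order divisible by $4$, among other cases.

\begin{cor}\label{dobson}
Consider only Cayley (di)graphs of $R$ whose automorphism group is not as small as possible. As $n\to\infty$, the proportion of
these that are normal tends to $1$
\begin{enumerate}
\item[\rm(1)] for digraphs, if $\nu(R)>0$, and in particular if $R$ is nilpotent and $4\mid n$;
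\item[\rm(2)] for graphs, if $R=\Z_n$ and $4\mid n$;
\item[\rm(3)] for graphs, if $\kappa(R)>0$ and $R\not\cong\Dic\times E$.
\end{enumerate}
For graphs on $\Dic\times E$, the proportion tends to $0$.
\end{cor}

\begin{proof}
For (1), compare Theorems \ref{digraphs} and \ref{nonnordi}. In a $2$-group of order at least $4$, a subgroup of index $2$ meets
the centre nontrivially, which gives the nilpotent case. Part (2) is immediate from Theorem \ref{circulant}. The remaining
statements follow by comparing Theorems \ref{main} and \ref{nonnor}. The group $Q_8\times E$ does not arise in (3), because the
proof of Lemma \ref{gap} produces two distinct nontrivial squares whenever $\kappa(R)>0$.
\end{proof}

\end{document}
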